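\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{nr}[theorem]{Notation and Remark}
\newtheorem{reminder}[theorem]{Reminder}
\newcommand\reg{\operatorname{reg}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\vol{\operatorname{vol}}
\newcommand\len{\operatorname{length}}
\newcommand\PP{\mathbb P}
\newcommand\LL{\mathbb L}
\newcommand\BB{\mathbb B}
\newcommand\CC{\mathbb C}
\newcommand\cA{\mathcal A}\newcommand\cC{\mathcal C}
\newcommand\cE{\mathcal E}\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}\newcommand\cI{\mathcal I}
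\newcommand\cJ{\mathcal J}\newcommand\cK{\mathcal K}
\newcommand\cM{\mathcal M}\newcommand\cN{\mathcal N}
\newcommand\cO{\mathcal O}\newcommand\cQ{\mathcal Q}
\newcommand\cR{\mathcal R}\newcommand\cS{\mathcal S}
\newcommand\cT{\mathcal T}\newcommand\cU{\mathcal U}
\newcommand\cW{\mathcal W}\newcommand\cX{\mathcal X}
\newcommand\fa{\mathfrak a}\newcommand\fb{\mathfrak b}
\newcommand\fh{\mathfrak h}

\begin{document}
\title[Regularity in large degree]{Smooth projective varieties of large degree satisfy the Eisenbud--Goto bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth non-degenerate variety $X\subset\PP^r_\CC$ satisfies $\reg X\le\deg X-\operatorname{codim}X+1$ as soon as its degree exceeds a constant depending only on $r$. Thus, in each projective space, the Regularity Conjecture holds for all but finitely many families of smooth varieties. We deduce this from a more precise result: if the degree $d$ is large and $\reg X>d-K\sqrt d$, then either $X$ is a divisor on a scroll over a curve, or its regularity is computed by the restriction of its ideal sheaf to a line.
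\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with smooth projective varieties whose Castelnuovo--Mumford regularity is close to their degree.

Let $X\subset\PP^r=\PP^r_\CC$ be a smooth irreducible non-degenerate variety of dimension $n$, codimension $e$ and degree $d$, with ideal sheaf $\cI$. The Regularity Conjecture of Eisenbud and Goto \cite{EG} predicts that
\[
\reg X\le d-e+1.
\]
This is known for curves \cite{GLP} and for smooth surfaces \cite{P,L1}. For smooth threefolds one has $\reg X\le d-e+2$ (cf.\ \cite{K}). In arbitrary dimension the bounds of Mumford and of Bertram, Ein and Lazarsfeld \cite{BEL} are of the order of a multiple of $d$. Kwak and Park \cite{KP} proved $\reg X\le n(d-2)+1$ for $e\geq 2$ and, completing work of Noma, $\reg\cO_X\le d-e$. For singular varieties the conjecture is false \cite{MP}, even for surfaces \cite{HK}. We prove (cf.\ Corollary \ref{final}):

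\begin{theorem}\label{A}
For each $r$ there is a number $d_0(r)$ such that every smooth irreducible non-degenerate variety $X\subset\PP^r$ of degree $d\ge d_0(r)$ satisfies $\reg X\le d-e+1$.
\end{theorem}

We do not make $d_0(r)$ explicit, and the conjecture remains open below this bound.

By \cite{GLP}, a curve of maximal regularity and degree $d>r+1$ has an extremal secant line. Varieties with such lines were studied by Bertin \cite{Be} and by Brodmann and Schenzel \cite{BS}. We show that, in any dimension, lines are responsible for large regularity. Let $\ell(X)$ be the least integer $a$ such that $\cI(a)\otimes\cO_\LL$ is globally generated for all lines $\LL\subset\PP^r$. If $X$ contains no line, this is the maximal length of $X\cap\LL$. Clearly $\ell(X)\le\reg X$, and $\ell(X)\le d-e+1$ by Lemma \ref{length}. Certain divisors on scrolls over curves, which we call {\sl scrollar}, are treated directly in Section 2. For all other varieties we get (cf.\ Theorem \ref{main}):

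\begin{theorem}\label{B}
Fix $r$ and $K>0$. If $n,e\ge2$, if $d$ is sufficiently large and if $X$ is not scrollar, then
\[
\reg X\le\max\{\ell(X),\,d-K\sqrt d\}.
\]
\end{theorem}

In particular (cf.\ Corollary \ref{final}):

\begin{corollary}\label{C}
Let $n,e\ge2$, $d\ge d_0(r)$ and $\reg X=d-e+1$. Then $\ell(X)=d-e+1$ or $X$ is a scroll over a curve.
\end{corollary}

The starting point is an idea of \cite{BS}: a curve of maximal regularity behaves much better after its extremal secant line has been added. We add to $X$ thickenings of all lines whose contact with $X$ is $d-O(\sqrt d)$. In Section 3 we show that these lines account for all curves of such high contact. In Section 4 we bound their number, and in Section 5 we construct the thickenings. In Section 6 we show that the enlarged scheme has regularity at most $d-K\sqrt d$.

Several techniques are borrowed. Section 2 adapts the method of \cite{GLP}; earlier bounds for scrolls are in \cite{Be,NP}. We use Bogomolov's theorem in the manner of Reider \cite{R}, and the thickenings arise by elementary modifications in the spirit of Langton. Section 6 combines the familiar filtration by multiplier ideals (cf.\ \cite{L2}) with the differentiation of an auxiliary polynomial, as in Diophantine approximation.

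\section{Divisors on Scrolls}

\begin{notation}
From now on $n,e\ge2$. We put $V=H^0(\PP^r,\cO(1))$ and write $V_\Lambda\subset V$ for the forms vanishing on a linear subspace $\Lambda$. Let $H$ be the hyperplane class and $\cN$ the normal bundle of $X$. We set
\[
\cE=\cN(-1),\qquad R=c_1(\cE)=K_X+(n+1)H,\qquad D=(d-1)H-R.
\]
The bundle $\cE$ is generated by $V^*$. The class $D$ is the double point divisor, which is base point free by a result of Mumford (cf.\ \cite[Proposition 2.2]{I}). For a divisor $B$ on $X$ we put $\deg B=BH^{n-1}$. Pull-backs are often omitted from the notation.
\end{notation}

\begin{definition}
We call $X$ {\sl scrollar of relative degree $f\ge1$} if there are a smooth projective curve $C$, a quotient bundle $\cW$ of $V\otimes\cO_C$ of rank $n+1$ and a divisor $A$ of positive degree on $C$ such that the natural map $\PP(\cW)\to\PP^r$ sends a member of $|fH+A|$ isomorphically onto $X$.
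\end{definition}

\begin{reminder}\label{roth}
(A) A subbundle of $V\otimes\cO_C$ without global sections has a filtration whose quotients are line bundles of negative degree (cf.\ \cite[\S1]{GLP}). Applying this to the kernel of $V\otimes\cO_C\to\cF$, we see that a scroll $X=\PP(\cF)$ over $C$ is scrollar with $f=1$.

(B) By \cite[Theorems 3.8, 4.2]{I}, if $D$ is not ample, then $X$ is an isomorphic projection of a Roth variety. The latter is the isomorphic image of a member of $|fH+A|$, with $\deg A=1$, on a $\PP^n$-bundle over $\PP^1$. If $f=1$ it is a scroll. If $f\ge2$, the center of the projection misses all the fibres $\PP^n$. So $D$ is ample unless $X$ is scrollar.
\end{reminder}

\begin{proposition}\label{scroll}
If $X$ is scrollar of relative degree $f$, then $\reg X\le d-f(e-1)$.
\end{proposition}

\begin{proof}
Let $\cM=\ker(V\otimes\cO_C\to\cW)$, a bundle of rank $e$, and let $\alpha=\deg\cW-e+1$. In the filtration of Reminder \ref{roth} (A) each quotient has degree $\ge-\alpha$, and any two have total degree $\ge-\alpha-1$. Let $\cA'$ be a general line bundle of degree $g(C)-1+\alpha$ and put $\cA=\cA'(A)$. Then $\cA'$, $\cA$, $\cA'\otimes\cM$, $\cA\otimes\cM$ and $\cA\otimes\wedge^2\cM$ have no $H^1$. Set
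\[
h=h^0(\cA)=\alpha+\deg A,\qquad m=h+(f-1)\alpha=d-f(e-1).
\]
Push forward the Koszul resolution of $\PP(\cW)\subset C\times\PP^r$ to $\PP^r$. The vanishings show that the direct images of $\cA$ and $\cA'$ from $\PP(\cW)$ are generated by $H^0(\cA)$ and $H^0(\cA')$, and that the first has linear relations. They also show that $H^0(\cA)\otimes\Sym^fV\to H^0(\cA\otimes\Sym^f\cW)$ is onto. So the sequence $0\to\cA'(-f)\to\cA\to\cA_X\to0$ yields a presentation
\[
\cF=\cO(-1)^l\oplus\cO(-f)^\alpha\stackrel{\psi}{\longrightarrow}\cO^h\longrightarrow\cA_X\longrightarrow0.
\]
The maximal minors of $\psi$ generate $\cI$. Consider the Eagon--Northcott complex $\cdots\to\cF_2\to\cF_1\to\cI\to0$. Its term $\cF_{p+1}$ is $(m+p)$-regular. Writing $\mathcal H_p$ for the homology at $\cF_p$, it remains to show that $H^{p+i}(\mathcal H_p(m-i))=0$ for $p,i\ge1$.

Let $\cK=\ker(\psi|_X)$ and let $\cU$ be the kernel of the surjection $\cK\to\cN^*\otimes\cA$ given by the derivative of $\psi$. Locally our complex is equivalent to a Koszul complex on generators of $\cI$, and $\mathcal H_p=\wedge^p(\cU\otimes\cA^{-1})$. On a fibre $X_c$ of $X\to C$ we have exact sequences
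\begin{gather*}
0\to\cO^{h-1}\to\cF^*\to\cK^*\to0,\qquad 0\to\cN\to\cK^*\to\cU^*\to0,\\
0\to\cO\to\cO(1)^e\oplus\cO(f)\to\cN\to0.
\end{gather*}
Hence $\wedge^q\cU^*|_{X_c}$ is built from line bundles $\cO(s)$ in homological degrees $j\ge 0$ with $s+j\ge q$. As $\cO_{X_c}$ is $(f-1)$-regular, this sheaf is $(f-1-q)$-regular. Now $\cU^*|_{X_c}$ has rank $u=l+\alpha-h+1-e$ and determinant $\cO(l+f\alpha-e-f)$. So $\wedge^p\cU=\wedge^{u-p}\cU^*\otimes\det\cU$ is $(m+p-2)$-regular on all fibres. Thus the direct images of $\mathcal H_p(m-i)$ on $C$ vanish in degrees $\ge p+i-1$, and the claim follows.
\end{proof}

\section{Curves of High Contact}

\begin{notation}\label{lines}
Let $\LL\subset\PP^r$ be a line. For a sheaf $\cF$ we write $\cF|_\LL$ for $\cF\otimes\cO_\LL$ modulo torsion. Let $-a(\LL)$ be the least degree of a summand of $\cI|_\LL$, so that $\ell(X)=\max a(\LL)$. Let $b(\LL)$ be the number of common zeros on $X\setminus\LL$ of $n$ general forms in $V_\LL$. If $\LL\not\subset X$, then $b(\LL)=d-a(\LL)$. If $\LL\subset X$, then $\cI|_\LL=\cN^*|_\LL$ and $b(\LL)=D\LL\le d-a(\LL)$.

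Let $\cI_0$ be the kernel of a surjection $\cI\to\cO_\LL(-a(\LL))$ and set $\cC=(\cI_\LL/\cI_0)(1)$. This is an $\cO_X$-module generated by $V_\LL$. It agrees with $\cO_X(1)$ off $\LL$, and if $\LL\subset X$ it has $n$ generators at the generic point of $\LL$.
\end{notation}

\begin{lemma}\label{length}
Let $z_1,\dots,z_n\in V_\LL$ generate $\cC$ outside a finite set, as general forms do. Let $\cC^0$ be the quotient of $\cO_X^n$ by the Koszul relations of the $z_i$. Then $\cC^0\to\cC$ is injective, with cokernel of length $d-a(\LL)$. Moreover $a(\LL)\le d-e+1$.
\end{lemma}

\begin{proof}
The zero scheme of the $z_i$ on $X$ has dimension $\le1$, so the truncated Koszul complex resolves $\cC^0$. In particular $\cC^0$ has positive depth everywhere. The Hilbert polynomials of $\cC^0$ and $\cC$ are that of $\cO_X(1)$ minus $d$ and minus $a(\LL)$ respectively. So the kernel has finite length, hence is zero, and the cokernel has the stated length. By Kodaira vanishing $h^0(\cC^0)=n$, while $h^0(\cC)\ge r-1$. Thus $d-a(\LL)\ge e-1$.
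\end{proof}

\begin{notation}\label{seq}
(A) Theorem \ref{B} will be proved by contradiction. Until the end of Section 6 we fix $r$, $n$, a sequence of {\sl non-scrollar} varieties $X\subset\PP^r$ with $d\to\infty$, and a non-principal ultrafilter on the index set. All objects attached to $X$ are sequences of objects. All assertions are meant for the indices in some member of the ultrafilter, and $O(\cdot)$ and {\sl bounded} are understood accordingly. An assertion which holds for every sequence of objects holds for all objects at almost every index, as one sees by choosing counterexamples.

(B) We put $\delta=\lceil\sqrt d\,\rceil$ and call a number {\sl small} if it is $O(\delta)$. A line $\LL$ is {\sl long} if $d-a(\LL)$ is small. By Reminder \ref{roth} and Lemma \ref{length} we have $b(\LL)>0$ for all lines.
\end{notation}

\begin{reminder}\label{tools}
(A) By the double point formula \cite[9.3]{F} and Kleiman transversality, the double point class $DH-c_2(\cE)$ of a general projection to $\PP^{n+2}$ is non-negative on every surface in $X$.

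(B) Let $\cF$ be a torsion-free sheaf of rank two on a smooth projective surface and let $P$ be nef. Assume that $c_1(\cF)^2-4c_2(\cF)\ge P^2-s>0$ with $s\ge0$. By Bogomolov's theorem and the Hodge index theorem (cf.\ \cite{R}) there is a saturated subsheaf $\cF'$ of rank one with $(2c_1(\cF')-c_1(\cF))P\ge P^2-s$.

(C) Let $A,B$ be nef classes on a projective variety of dimension $w$. Then the sequence $A^jB^{w-j}$ is log-concave, and $A-B$ is big if $A^w>wA^{w-1}B$ (Siu's inequality); cf.\ \cite[1.6, 2.2.15]{L2}. On a smooth projective variety, a class which is not pseudo-effective is negative on a covering family of curves \cite{BDPP}.
\end{reminder}

\begin{lemma}\label{plane}
Let $\Pi$ be a plane and let $C$ be the closure of the curve cut out on $X\setminus\Pi$ by $n-1$ general forms in $V_\Pi$. Then $\deg C\ge d/4$.
\end{lemma}

\begin{proof}
By Castelnuovo's genus bound, $\deg R\le d^2/2+O(d)$. Suppose first that $\Pi\not\subset X$, and let $k$ be the degree of the divisorial part $C'$ of $X\cap\Pi$. Our forms cut out the cycle $C+C'$. On each component of $C'$ there is a non-zero map $\cN^*\to\cO(-k)$. As $\cE$ is globally generated, we get $k(k-1)\le RC'\le\deg R$. Suppose now that $\Pi\subset X$ and $R|_\Pi=\cO(k)$. Blowing up $\Pi$ we find $\deg C=d-1-k$ and $0\le RC=\deg R-k-k^2$. In both cases $k\le d/\sqrt2+O(1)$.
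\end{proof}

\begin{lemma}\label{square}
Assume that $b(\LL)$ is small for some line $\LL$. Then there is a constant $C_1$ such that, on every smooth projective surface $S$ mapping to $X$,
\[
R^2\le C_1\delta d\,H^2\qquad\text{and}\qquad DH\ge\tfrac d3H^2.
\]
\end{lemma}

\begin{proof}
The closure of the curve cut out on $X\setminus\LL$ by $n-1$ general forms in $V_\LL$ is smooth and connected and carries a pencil of degree $b(\LL)$. By the Castelnuovo--Severi inequality its genus is $O(\delta d)$. The sectional genus of $X$ is at most $d$ larger, so $\deg R=O(\delta d)$.

Let $h$ be the pull-back of $H$ to $S$. The graph in $X\times S$ is cut out by sections of $H+h$. So $H+h-F$ is nef on its blow-up, where $F$ is the exceptional divisor. Expanding $R(H+h-F)^{n+1}\ge0$ gives
\[
R\,(R+(n+1)H)\cdot S\le\tbinom{n+1}2\deg R\cdot h^2.
\]
This proves the first inequality. The second follows from it and from $0\le D^2=2(d-1)DH-(d-1)^2H^2+R^2$.
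\end{proof}

\begin{nr}\label{quot}
Let $c=2r-2$ and $c'=c(e-2)$. Let $\cE'$ be the cokernel of a map $\cO_X(-c)^{e-2}\to\cE$ given by general elements of $V^*\otimes\Sym^cV$. On every line $\LL\subset X$ the following holds.
\begin{itemize}
\item[(a)] The sections generically generate the quotient of $\cE|_\LL$ by two summands of largest degree.
\item[(b)] The torsion of $\cE'\otimes\cO_\LL$ has bounded length.
\end{itemize}
Indeed, for a fixed line (a) fails in codimension $>c$. The same bound holds for the condition that one section vanishes on a divisor of degree $c+1$ modulo the saturation of the previous ones. The lines depend on at most $c$ parameters.

If $b(\LL)$ is small and $\cE'|_\LL$ has an invertible quotient of small degree, then by (a) all but one of the summands of $\cE|_\LL$ have small degree. So $\LL$ is long.
\end{nr}

\begin{proposition}\label{curves}
Let $C$ be a smooth projective curve and $\nu:C\to\PP^r$ a morphism with $\gamma=HC>0$. Assume one of the following conditions.
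\begin{itemize}
\item[(i)] $\nu^*\cI$ has an invertible quotient of degree $\le-(d-O(\delta))\gamma$.
\item[(ii)] $\nu(C)\subset X$, $DC=O(\delta)\gamma$, and $\nu^*\cE'$ has an invertible quotient $\cM$ of degree $O(\delta)\gamma$.
\end{itemize}
Then a general point of $\nu(C)$ lies on a long line.
\end{proposition}

\begin{proof}
If $\nu(C)\subset X$, then (i) implies (ii). Indeed, $\cE$ and $D$ are nef, so $DC=O(\delta)\gamma$ and $\nu^*\cE$ has a quotient of rank $e-1$ and degree $O(\delta)\gamma$. Divide it by the saturation of our $e-2$ sections, supplemented if necessary by elements of $V^*$.

{\sl Step 1.} The bundle $\nu^*\Omega_{\PP^r}(1)$ has rank $r$ and degree $-\gamma$, so its twist by $H/2r$ is not nef. Replacing $C$ by a finite cover, we find a line subbundle $\cT\subset\nu^*T_{\PP^r}(-1)$ of degree $k\ge\gamma/2r$. It defines a line $\LL_y$ through each point $y$ of the curve. We claim that $b(\LL_y)$ is small for general $y$.

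Let $\Phi(y,\lambda_1,\dots,\lambda_{e-1})$, with $\lambda_i\in V^*$, be the Chow form of $X$. For fixed $\lambda_i$ it is a section of $\cI(d)$. Its differential along $X$ is the product of $\lambda_1\wedge\dots\wedge\lambda_{e-1}\in\wedge^{e-1}\cE$ with the double point section of $\cO(D)$. Let $\Psi$ be this section if $\nu(C)\subset X$, and let $\Psi=\Phi$ otherwise. In either case $\Psi$ takes values on $C$ in a line bundle of degree $\le O(\delta)\gamma$, and depends only on the $\lambda_i$ modulo $y$.

Take general $\lambda_i$ and let $\lambda$ span $\cT$. The coefficient of $\tau^j$ in $\Psi(y,\lambda_1+\tau\lambda,\lambda_2,\dots)$ is a map from $\cT^j$ to that line bundle. So this non-zero polynomial in $\tau$ has small degree. Each of the $b(\LL_y)$ points of $X\setminus\LL_y$ in $\langle\LL_y,\lambda_1,\dots,\lambda_{e-1}\rangle$ lies in one of the spaces $\langle y,\lambda_1+\tau\lambda,\lambda_2,\dots\rangle$. At such a space the Chow form has multiplicity at least the number of its points on $X$. So our polynomial has at least $b(\LL_y)$ roots, counted with multiplicity. This proves the claim.

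If $\LL_y\not\subset X$ we are done. So assume that all $\LL_y$ lie in $X$.

{\sl Step 2.} We work on the ruled surface over $C$ formed by the $\LL_y$, with fibre $F$. The curve $C$ is a section with $C\equiv H+kF$. As $DH\le DC$, Lemma \ref{square} and Reminder \ref{tools} (A) show that $dH^2$, $RH$ and $c_2(\cE)$ are $O(\delta)\gamma$.

Let $\cS$ be the saturation of $\cO(-c)^{e-2}$ in $\cE$ and let $\cG=\cE/\cS$. Then $c_1(\cS)=\Delta-c'H$, where $\Delta$ is effective and $\Delta F$ is bounded. The class $G=c_1(\cG)=R+c'H-\Delta$ is nef. So $\Delta H$ and $\Delta C$ are $O(\delta)\gamma$, and $GC\ge(d-O(\delta))\gamma$.

The sheaf $\cS^*\subset\cO(c)^{e-2}$ is filtered by sheaves of rank one with first Chern classes $cH-\Delta_i$, where the $\Delta_i$ are effective with sum $\Delta$. Irreducible curves on our surface have self-intersection $\ge-H^2$. Hence $c_2(\cS)\ge-O(\delta)\gamma$, and so
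\[
c_2(\cG)+\Delta G\le O(\delta)\gamma.
\]
Both terms are non-negative. Therefore $C\not\subset\Delta$, and $\cM$ is a quotient of $\cG$.

Put $\cF=\ker(\cG\to\cM)$ and $P=G+C$. Then $c_1(\cF)=G-C$ and
\[
c_1(\cF)^2-4c_2(\cF)=P^2-4c_2(\cG)-4\deg\cM\ge P^2-O(\delta)\gamma>0.
\]
By Reminder \ref{tools} (B), $\cF$ has a torsion-free quotient of rank one whose class $\xi$ satisfies $(\xi+C)P\le O(\delta)\gamma$. The corresponding quotient of $\cG$ has a nef class $\xi'\in\{\xi,\xi+C\}$. Thus $k\,\xi'F\le\xi'C\le O(\delta)\gamma$, so that $\xi'F$ is small. We conclude by \ref{quot}.
\end{proof}

\section{Syzygies of Small Degree}

A divisor is called {\sl mobile} if its linear system is non-empty and has no fixed component.

\begin{lemma}\label{reider}
Let $\LL$ be long and let $z_1,\dots,z_n\in V_\LL$ be general. Let $\cC'\supset\cC^0$ be a coherent $\cO_X$-module such that $\cC'/\cC^0$ has small length. Let $B$ be mobile of small degree and let $\sigma\in H^0(\cC'(B))$. Then, at the generic point of $X$,
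\[
\beta\sigma=\textstyle\sum\beta_iz_i,
\]
where $0\ne\beta\in H^0(\cO_X(B'))$, $\beta_i\in H^0(\cO_X(B+B'))$ and $\deg B'$ is small.
\end{lemma}

\begin{proof}
There is a scheme $\zeta$ of small length such that $\sigma$ maps $\cI_{\zeta/X}(-B)$ to $\cC^0$. Let $U\subset\CC^n=\langle z_1,\dots,z_n\rangle$ be general of dimension $n-2$. As $X\cap\LL$ is curvilinear or equal to $\LL$, the surface $S\subset X$ cut out by $U$ is smooth. We have
\[
0\to\cO_S(-H)\to(\CC^n/U)\otimes\cO_S\to\cC^0\otimes\cO_S\to0,
\]
so the last sheaf has no subsheaf of finite length. Pulling back by $\sigma$ we get an extension $\cF$ of $\cI_{\zeta\cap S/S}(-B)$ by $\cO_S(-H)$, with $c_1^2-4c_2\ge d-O(\delta)$. By Reminder \ref{tools} (B) with $P=H$, its maximal destabilizing subsheaf has degree $\ge-O(\delta)$. So this subsheaf maps non-trivially to $\cO_S(-B)$. It thus defines a canonical rational lifting of $\sigma$ to $(\CC^n/U)\otimes\cO_S(B)$, with polar divisor of small degree $y$. If $n=2$ we are done.

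Let $n\ge3$. Over the locus in $X$ where the $z_i$ do not all vanish, the pairs $(x,U)$ with $U(x)=0$ form a $\PP^{n-2}$-bundle. On it the liftings have a polar divisor of class $B'+q\varphi$, where $\varphi=c_1(U^*)$, $q\ge0$ and $B'$ comes from $X$. Suppose that $q=0$. Then, for general $x$, the liftings are regular on $\PP^{n-2}$, and so are induced by a single element of $\CC^n\otimes\cO(B)_x$. This gives the required relation. So it suffices to show that $q=0$ and that $\deg B'$ is small.

Restrict to a general pencil of subspaces $U$ and a general hyperplane of $\PP^r$. We get a smooth surface section of $X$, blown up in $d$ points, on which $\varphi$ is the class of a fibre. On it $\cF$ becomes an extension of $\cO(-B)$ by $\cO(\varphi-H)$. It has a saturated subsheaf $\cO(-B-E)$ with $E=B'+q\varphi+m\epsilon$. Here $\epsilon$ is the exceptional curve over $\LL$ if $\LL\subset X$, and $m=0$ otherwise. We have $y=E\varphi=\deg B'+m$ and
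\begin{align*}
0\le c_2(\cF(B+E))&=(B+E+\varphi-H)E\\
&=B'^2+BB'-q(d-2y-\deg B)-m^2+m.
\end{align*}
As $B^2\ge0$, the Hodge index theorem gives
\[
B'^2+BB'\le(y-m+\tfrac12\deg B)^2/d\le2m^2/d+O(1).
\]
Hence $q=0$ and $m$ is bounded.
\end{proof}

\begin{notation}
A {\sl small syzygy} is an element of the kernel of $V\otimes H^0(\cO_X(B))\to H^0(\cO_X(B+H))$, for some $B$ of small degree. The small syzygies span a subspace of $V\otimes\CC(X)$. For $U\subset V$ let $\rho(U)$ be the rank of $U\otimes\CC(X)$ modulo this subspace.

At a general point $x\in X$ the small syzygies cut out a linear space $P_x\ni x$ of dimension $\rho(V)-1$. Let $T$ be the closed image of the rational map $x\mapsto P_x$ in the Grassmannian. In the rest of this section, $B$ denotes the mobile divisor of which the Pl\"ucker coordinates of $P_x$ are sections. Its degree is small.

Let $\BB$ be the scheme of lines defined by the determinantal condition $\rho(V_\LL)\le n$. It is cut out in the Grassmannian of lines by equations of bounded degree. By Lemma \ref{reider}, applied to the elements of $V_\LL$, every long line belongs to $\BB$.
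\end{notation}

\begin{lemma}\label{rank}
We have $\rho(V_v)\ge n+1$ for all points $v$, and $\rho(V_\Pi)\ge n$ for all planes $\Pi$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be a linear space with $j=\rho(V_\Lambda)\le n$ and let $z_0,\dots,z_j\in V_\Lambda$ be general. By Cramer's rule $\beta z_0=\sum_{i>0}\beta_iz_i$ with $\beta,\beta_i\in H^0(\cO_X(B))$ and $\beta\ne0$. Consider the common zeros on $X\setminus\Lambda$ of $z_1,\dots,z_j$ and $n-j$ general linear forms. They are isolated points of a linear section of $\{\beta=0\}$, so there are at most $\deg B$ of them. But there are at least $d-1$ if $\Lambda$ is a point. If $\Lambda$ is a plane and $j<n$, there are at least $d/4$ by Lemma \ref{plane}.
\end{proof}

\begin{proposition}\label{finite}
If there is a long line, then $\BB$ is finite of bounded length, and its lines are pairwise disjoint.
\end{proposition}

\begin{proof}
By B\'ezout's theorem the length is bounded once $\BB$ is finite. We have $n+1\le\rho(V)\le n+2$. If $\rho(V)=n+2$, each line of $\BB$ lies in all $P_x$. By Lemma \ref{rank} the $P_x$ have no common plane, and we are done.

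So let $\rho(V)=n+1$. By Lemma \ref{rank} the $P_x$ have no common point, and each line of $\BB$ meets the general $P_x$ in exactly one point. If two lines of $\BB$ met in $v$ and spanned $\Pi$, we would get $\rho(V_v)+\rho(V_\Pi)\le2n$. So the lines are disjoint.

Suppose that $T$ is a curve, and let $\cW$ be the universal bundle on its normalization. As the $P_x$ have no common point, $X$ maps regularly to this normalization and so is a divisor $fH+A$ on $\PP(\cW)$. Here $\deg A=d-f\deg\cW=d-\deg B>0$. So $X$ is scrollar, contrary to our assumption. Thus $\dim T\ge2$.

Assume now that $\BB$ is infinite. It then contains a curve of bounded degree. Over the normalization of this curve we get a ruled surface $W$, belonging to a bounded family, with a finite map to $\PP^r$. Let $h$ be its hyperplane class and $h_1$ a bounded very ample multiple. Let $\cX\subset X\times W$ be the irreducible divisor swept out by the pairs $(x,y)$ in which $y$ is the intersection of $P_x$ with a ruling. It dominates both factors. Its general fibres over $X$ are sections $C\subset W$, which are nef and of bounded degree. Its general fibres over $W$ are divisors $X_y$, which move without fixed component and have degree $f\le\deg B$.

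{\sl Step 1: numerical estimates.} We compute on a general surface section $S$ of $X$. By the Hodge index theorem $B^2$, $BX_y$ and $X_y^2$ are bounded. As $\dim T\ge2$, the first two are positive. The inequality $2f\deg B\ge d\,BX_y$ then shows that $f\to\infty$.

A general member of $|B|$ on $S$ is an integral curve of small degree with a pencil of bounded degree. Its geometric and arithmetic genera differ by at most $B^2$. So $RB$ is small, by the Castelnuovo--Severi inequality. As $mB-H$ is big for some small $m$, and $R$ is nef, we get
\begin{equation}\label{genus}
\deg R=O(d).
\end{equation}
Two general $X_y$ intersect in a cycle of bounded degree. So the multiplicity of a general $X_y$ at a given point $x$ is bounded. In the Taylor expansion of $\cX$ along $\{x\}\times W$, a non-zero leading coefficient defines a divisor numerically equivalent to $C$. Hence the multiplicities of $\cX$ at all points are bounded, say by $\mu$.

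{\sl Step 2: the locus $x=y$.} Let $\Delta\subset X\times W$ be the scheme defined by the minors of the pair $(x,y)$. These are sections of $H+h$. Let $A\subset W$ be a general member of any very ample system and let $\cX_A=\cX\cap(X\times A)$. Take general linear combinations $\omega_0,\dots,\omega_n$ of the minors. Let $s$ be the number of common zeros of $\omega_1,\dots,\omega_n$ on $\cX_A\setminus\Delta$.

On $\cX$ the linear forms $\omega_i(\cdot,y)$ vanish at the point $y\in P_x$, so they are dependent on $P_x$. By Cramer's rule $\sum\beta_i\omega_i=0$, where $\pm\beta_i$ is the determinant on $P_x$ of the $\omega_j(\cdot,y)$ with $j\ne i$ and any $u\in V$, divided by $u(y)$. So $\beta_0$ is a non-zero section of $B+(n-1)h$ which vanishes at our $s$ points. Therefore $s\le(B+(n-1)h)(H+h)^{n-1}\cX_A$, that is,
\begin{gather*}
(H+h)^n\cX_A-s\ge\Gamma_0A,\\
\text{where }\Gamma_0=(d-\deg B)\,C+\big(f-(n-1)BX_yH^{n-2}\big)h.
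\end{gather*}
By Step 1 the class $\Gamma_0$ is nef and $\Gamma_0^2/d\to\infty$. The left-hand side above is the contribution of $\Delta$. We shall bound it by $\Gamma_1A$ for a class $\Gamma_1$ of volume $O(d)$ which does not depend on $A$. Then $\Gamma_1-\Gamma_0$ is pseudo-effective, which is a contradiction.

{\sl Step 3: the image of $W$ is not in $X$.} Let $\Gamma$ be the divisorial part of $\Delta\simeq X\times_{\PP^r}W\subset W$. The scheme $\Delta\cap(X\times A)$ is curvilinear of length $\Gamma A$. So its contribution is at most $\mu\Gamma A$, and we take $\Gamma_1=\mu\Gamma$.

As $\Gamma$ is part of a proper intersection of $n+1$ sections of $H+h$, we get $(R+H)\Gamma=O(d)$ from (\ref{genus}). On each component $\Gamma'$ of $\Gamma$ there is a non-zero map $\cN^*\to\cO(-\Gamma)$, whence $\Gamma\Gamma'\le(R+H)\Gamma'$. If $P$ is the positive part of $\Gamma$, it follows that $\vol\Gamma=P\Gamma\le(R+H)\Gamma=O(d)$.

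{\sl Step 4: the image of $W$ is in $X$.} Now $\Delta\simeq W$ is a graph. Blowing it up, we see that its contribution is at most $(\cX+\mu(K_X+2nH))|_\Delta\cdot A$. Put $N=H+h_1$ and $G=\cX+\mu\,c_1(\Omega_{X\times W}(2N))$. We may take $\Gamma_1=G|_\Delta$.

Along any curve, the initial form of $\cX$ is a non-zero map $\cO(-\cX)\to\Sym^j\Omega_{X\times W}$ with $j\le\mu$. As $\Omega_{X\times W}(2N)$ is globally generated, $G$ is nef. By (\ref{genus}) we have $GN^{n+1}=O(d)$, whence $G^2N^n=O(d)$ by log-concavity. Finally, $\Delta$ is a component of a proper intersection of $n$ sections of $H+h$. So $\vol\Gamma_1=G^2\Delta\le G^2N^n=O(d)$.
\end{proof}

\section{Thickenings of Long Lines}

In this section we fix a long line $\LL$ and put $a=a(\LL)$.

\begin{definition}
Let $\cQ=\cI/\fb$ be a pure one-dimensional sheaf of multiplicity $\mu$, annihilated by a bounded power of $\cI_\LL$. Let $\fa$ be its annihilator and $Z$ the scheme defined by $\fa$. We call $\cQ$ {\sl long} if $\chi(\cQ)\le-\mu d+O(\delta)$. We call it {\sl flat} if $\cO_Z$ is an iterated extension of copies of $\cO_\LL$. For example, $\cI/\cI_0$ is long and flat.
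\end{definition}

\begin{lemma}\label{long}
Let $\cQ$ be long. Then:
\begin{itemize}
\item[(a)] $\cQ\otimes\cO_\LL$ is the sum of $\cO_\LL(-a)$ and a sheaf of small length. In particular $\cQ$ is generically isomorphic to $\cO_Z$.
\item[(b)] $\chi(\cO_Z)\ge\mu$.
\end{itemize}
\end{lemma}

\begin{proof}
(a): The sheaf $\cI_\LL^j\cQ/\cI_\LL^{j+1}\cQ$ is a quotient of a sum of copies of $\cI\otimes\cO_\LL(-j)$. So its invertible summands have degree $\ge-d-j$. As $\cQ$ is long, they all have degree $-d+O(\delta)$, and the torsion has small length. It remains to note that all summands of $\cI|_\LL$ other than $\cO_\LL(-a)$ have small degree.

(b): It suffices to show that $\cI_\LL/(\fa+\cI_\LL^2)$ has no quotient $\cO_\LL(-1)$. Otherwise $Z$ contains the double line on $\LL$ in some plane $\Pi$. By (a), the largest pure quotient of $\cQ$ on this double line is long. So we may assume that $Z$ is this double line. Then $\cR=\cI_0/\fb$ is a line bundle on $\LL$ of degree $\le-d+O(\delta)$.

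For local sections $g$ of $\cI_0$ and $g'$ of $\cI$ we have $g[g']=g'[g]\in\cI\cR$ in $\cQ$. Hence the image of $\cI_0$ in $\cI_\LL/\fa=\cO_\LL(-1)$ is zero if $\LL\subset X$, and has degree $\le\deg\cR$ otherwise. So there is a surjection $\cC\to\cO_\zeta$ which kills $V_\Pi$, where $\zeta\subset X\cap\LL$ has small colength.

Take general $z_0,\dots,z_{n-1}\in V_\Pi$ and $z_n\in V_\LL$. As $V_\Pi$ has codimension one in $V_\LL$, Lemma \ref{length} applies to $z_1,\dots,z_n$. Let $C$ be the reduced curve defined by $z_1,\dots,z_{n-1}$ as in Lemma \ref{plane}. Both $z_0$ and $z_n$ give injections $\cO_C\to\cC\otimes\cO_C$. So their cokernels have the same length, which is at most $d-a$. Using $z_0$ we see that $\zeta\cap C$, and hence $\LL\cap C$, has small length. Using $z_n$ we get
\[
\deg C=\len(\cO_C/z_n)\le\len(\LL\cap C)+d-a=O(\delta).
\]
This contradicts Lemma \ref{plane}.
\end{proof}

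\begin{nr}\label{tower}
(A) Let $\cQ$ be long and flat. Then $\fa$ belongs to a bounded family, since its Hilbert polynomial is bounded. Let $\cR$ be the quotient of $\fb|_\LL$ formed by the summands of degree $\le-d+O(\delta)$. The quotient of $\cI$ by $\ker(\fb\to\cR)$ is long, hence generically cyclic. So multiplication $\cI\otimes\fa\to\fb$ induces a generically surjective map $\fa|_\LL(-a)\to\cR$. We write its image as $\cT(-a)$. As $\deg\cT\ge-O(1)$, the cokernel has small length.

(B) Let $\cT\to\cO_\LL(j)$ be a surjection with $j\le0$. The corresponding invertible quotient of $\cR$ has degree $\le-d+O(\delta)$. It therefore extends $\cQ$ to a long quotient, whose annihilator is $\ker(\fa\to\cO_\LL(j))$. By Lemma \ref{long} (b) we get $j=0$. Thus $\cT$ is globally generated, and {\sl either $\cT$ is ample (or zero), or $\cQ$ extends to a long flat quotient of multiplicity $\mu+1$.}
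\end{nr}

\begin{lemma}\label{stop}
Starting from $\cI/\cI_0$, the extension process of \ref{tower} (B) stops after a bounded number of steps.
\end{lemma}

\begin{proof}
Let $\cQ$ arise in the process and put $A=H^0(\cO_Z)$. By flatness, a linear projection to $\LL$ identifies $Z$ with $\LL\times\Spec A$. So $Z$ is a family of lines, and $\Spec A$ is a closed subscheme of the Grassmannian. By Proposition \ref{finite} it suffices to show that $\Spec A\subset\BB$.

Let $V_A\subset V\otimes A$ consist of the linear forms vanishing on the family. Lift general $z_1,\dots,z_n\in V_\LL$ to $V_A$. We claim that each $z_0\in V_A$ satisfies a relation
\[
\beta z_0=\textstyle\sum\beta_iz_i\quad\text{on }X\times\Spec A,
\]
with $0\ne\beta\in H^0(\cO_X(B))$, $\beta_i\in H^0(\cO_X(B))\otimes A$ and $\deg B$ small. The components of this relation in a basis of $A$ are small syzygies, so the claim implies $\Spec A\subset\BB$. Removing common factors, we may always take $B$ mobile.

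For $A=\CC$ the claim is Lemma \ref{reider}. Assume it for the preceding quotient $\cQ'$, with algebra $A'=A/(\epsilon)$. On $\PP^r\times\Spec A$ let $\fa_A$ be the ideal of the family and let $\fb_A=\ker(\cI\otimes A\to\cQ)$. The identity $g[g']=g'[g]$ shows that $\fb_A\subset\fa_A$. So $\cC_A=(\fa_A/\fb_A)(1)$ is an $\cO_X\otimes A$-module. Let $\cC'$ be the kernel of the surjection $\cC_A\to\cC_{A'}$. Multiplication by $\epsilon$ embeds $\cC$ in $\cC'$. Comparing Hilbert polynomials, the cokernel has the small length $a+\deg\ker(\cQ\to\cQ')$.

Lift the coefficients of the relation over $A'$ and put $\sigma=\beta z_0-\sum\beta_iz_i\in H^0(\cC_A(B))$. The image of $\sigma$ in $\cC_{A'}(B)$ is a section of $\cK(B)$, where
\[
\cK=\ker(\cC_{A'}\to\cO_X(1)\otimes A')\subset\cQ'(1).
\]
If $\LL\not\subset X$, then $\cK=0$ by purity. If $\LL\subset X$, then $B\LL\le\deg B$, because $H-\LL$ is nef on a general surface section through $\LL$. As $\cQ'$ is filtered by line bundles of degree $\le-d+O(\delta)$, the sheaf $\cK(B)$ has no sections. In both cases $\sigma\in H^0(\cC'(B))$. Now Lemma \ref{reider} gives $\beta'\sigma=\epsilon\sum\beta_i'z_i$, which is a relation over $A$.
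\end{proof}

\begin{proposition}\label{thick}
Let $N\geq 1$ be small.
\begin{itemize}
\item[(a)] $H^1((\cI/\cI_0\cI_\LL^N)(k))=0$ for all $k\ge a-1$.
\item[(b)] If $\cQ=\cI/\fb$ is the last quotient of the process, then $(\fb\fa^{N-1})|_\LL(a-N)$ is globally generated.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\cQ$ be any long flat quotient, and let all summands of $\cT$ have degree $\ge j$, where $j\in\{0,1\}$. Consider a non-zero map $\fb\fa^{N-1}\to\cO_\LL(-t)$ with $t\ge d-O(\delta)$. As $N$ is small, the induced map on $\fb|_\LL\otimes(\fa|_\LL)^{\otimes(N-1)}$ factors through $\cR$ in the first variable. By \ref{tower} (A) it is therefore non-zero on $(\fa|_\LL)^{\otimes N}(-a)$. There it is symmetric, so it factors through $\cT^{\otimes N}(-a)$. Hence $-t\ge Nj-a$.

Thus all summands of $(\fb\fa^{N-1})|_\LL$ have degree $\ge Nj-a$. With $j=1$ this is (b). With $\cQ=\cI/\cI_0$ and $j=0$ it applies to the factors of the filtration $\cI\supset\cI_0\supset\cI_0\cI_\LL\supset\cdots$, and gives (a).
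\end{proof}

\section{A Vanishing Theorem}

\begin{nr}\label{J}
By Proposition \ref{finite} the long lines are disjoint and bounded in number. Let $Z_0$ be their union, possibly empty. Let $\fa$ and $\fb$ be the ideals which agree near each long line with those of Proposition \ref{thick} (b), and with $\cO$ and $\cI$ elsewhere. Choose a bounded $c_0$ such that $\fa(c_0)$ is globally generated. For a fixed integer $K>0$ we put
\[
N=K\delta,\qquad t=d-K\delta,\qquad\cJ=\fb\fa^{N-1},
\]
so that $\cI\fa^N\subset\cJ\subset\cI\fa^{N-1}$.

On any smooth curve mapping to $\PP^r$, all invertible quotients of $\cJ(t)$ have non-negative degree. For curves mapping into $Z_0$ this follows from Proposition \ref{thick} (b). For the others $\cI\otimes\fa^N\to\cJ$ is generically surjective, and we apply Proposition \ref{curves} (i).
\end{nr}

\begin{theorem}\label{vanish}
There is a constant $C_0$, independent of $K$, such that $H^i(\PP^r,\cJ(k))=0$ for all $i>0$ and $k\ge t+C_0\delta$.
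\end{theorem}

The proof is an induction over varieties mapping to $\PP^r$. At each step we look for a divisor of low degree which annihilates the cohomology.

\begin{nr}\label{good}
(A) Let $Y$ be a smooth irreducible projective variety, $\mu:Y\to\PP^r$ a morphism and $W=\mu(Y)$. We put
\[
(P,\Theta)=\begin{cases}(tH,\ K_0\delta H)&\text{if }W\not\subset X,\\ (tH-\frac12D,\ K_0\delta H+\varepsilon D)&\text{if }W\subset X.\end{cases}
\]
Both classes are nef. Below, $m$ is an integer depending only on $r$, which bounds the number of divisors added up in the proofs. We take $\varepsilon=1/(2rm)$. The large constant $K_0$ depends only on $r$ and, if Lemma \ref{square} applies, on a fixed choice of $C_1$. It does not depend on $K$.

(B) A $\mathbb Q$-divisor on $Y$ is {\sl positive} if it is $\mathbb Q$-linearly equivalent to $K_Y+\Delta+A$, where $(Y,\Delta)$ is klt and $A$ is nef and big. A positive line bundle $L$ has no higher cohomology and no higher direct images, by Kawamata--Viehweg vanishing. Let $\pi:Y'\to Y$ be a smooth alteration on which $\pi^*\Delta$ has simple normal crossing support. By the trace map, $L$ is a direct summand of $R\pi_*L'$, where $L'=K_{Y'/Y}+\pi^*L-\lfloor\pi^*\Delta\rfloor$. If $L-G\sim_{\mathbb Q}K_Y+\Delta+A$, then $L'-G$ is positive. So we may freely pass to smooth alterations. In particular we may make finitely many effective $\mathbb Q$-divisors integral.

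(C) An effective divisor $\fh$ is {\sl cheap} if $\fh$ and $m\Theta-\fh$ are nef. A complex $\cF$ on $Y$ is {\sl $p$-good} if, after an alteration, there is a cheap divisor $\fh$ with the following property: on all further alterations, and for all $L$ with $L-P$ positive, the maps
\[
H^i(L\otimes\cF)\to H^i(L(\fh)\otimes\cF)\qquad(i\ge p)
\]
are zero. Here $H^i$ is hypercohomology and pull-backs of complexes are derived.

A line bundle $G$ with $P+G$ nef is $1$-good. An extension of $p$-good complexes is $p$-good, by adding the two divisors. We write $\cF\approx\cF'$ if the two are joined by morphisms whose cones have cohomology sheaves annihilated by cheap divisors. Then $\cF$ is $p$-good if and only if $\cF'$ is.
\end{nr}

\begin{lemma}\label{derive}
Let $\lambda_1,\dots,\lambda_{e-1}\in V^*$ be chosen generally.
\begin{itemize}
\item[(a)] Let $W\not\subset X$, $\cI\cO_Y=\cO(-\Gamma)$ and $\cK=\ker(\cN^*|_\Gamma\to\cO_\Gamma(-\Gamma))$. The map $\cK\to\cO_\Gamma(-1)^{e-1}$ given by the $\lambda_i$ is injective, and its cokernel is annihilated by a cheap divisor.
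\item[(b)] Let $W\subset X$. The degeneracy scheme of $\cE^*\to\cO_Y^{e-1}$ lies in a cheap divisor.
\end{itemize}
\end{lemma}

\begin{proof}
In case (a) the determinant of the map is a non-zerodivisor on $\Gamma$, and we let $Z\subset\Gamma$ be its zero scheme. In case (b) let $Z$ be the degeneracy scheme. In both cases $Z$ is empty or Cohen--Macaulay of codimension two in $Y$. At its generic points $\lambda_2,\dots,\lambda_{e-1}$ are independent on $\cK$, respectively on $\cE^*$. It suffices to find a cheap divisor containing $Z$.

Project $X$ from $\lambda_2,\dots,\lambda_{e-1}$ to $\PP^{n+2}$. The Hilbert function of the image is at most $d\binom{j+n}n$ in degree $j$ (cf.\ \cite{C}). So the image lies on a hypersurface $g=0$ of degree $\le K_0\delta$. We may assume that $g(\lambda_1)\ne0$. On $Y$ we write
\[
g(x+\tau\lambda_1)=\tau^j\big(g_1(x)+\tau(\cdots)\big),
\]
where the form $g_1$ does not vanish on $W$. We show that $g_1$ vanishes on $Z$.

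We work near a generic point of $Z$, and lift $\mu$ to the affine cone. Pull back the ideal of $X$ by $(x,\tau_1,\dots,\tau_{e-1})\mapsto x+\sum\tau_i\lambda_i$. It has generators $u_1,\dots,u_e$ and contains $g(x+\tau_1\lambda_1)$. In case (b) all $u_i$ vanish on $Y$. In case (a) we may arrange that $u_1|_Y$ defines $\Gamma$ and that the others vanish on $Y$.

Substitute $\tau_1=\tau$ and $\tau_i=\tau s_i$ for $i>1$, and divide by $\tau$ those $u_i$ which vanish on $Y$. For $\tau=0$ the resulting $e$ equations determine the $s_i$ and define a copy of $Z$, of codimension $e$ in $Y\times\mathbb A^{e-2}$. So $\tau$ is a non-zerodivisor modulo these equations. Cancelling $\tau^j$ and putting $\tau=0$ gives the claim.
\end{proof}

\begin{lemma}\label{inside}
Let $W\subset X$ and $W\not\subset Z_0$. Then $L\mu^*\cI(-k)$ is $1$-good for every small $k$.
\end{lemma}

\begin{proof}
The cohomology sheaves of $L\mu^*\cI$ are the $\wedge^p\cN^*$, placed in degree $1-p$. Absorbing twists, we replace $P$ by $(d-K_1\delta)H-\frac12D$ for an arbitrary constant $K_1\ge1$. We must show that $\wedge^p\cE^*$ is $p$-good for $p\geq 1$.

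Principalize the degeneracy scheme of Lemma \ref{derive} (b). We see that, up to $\approx$, the bundle $\wedge^p\cE^*$ is an iterated extension of copies of $\cO$ and $\cO(-R)$. The first is $1$-good, and $P-R=\frac12D-(K_1\delta-1)H$. If $\varepsilon D-K_1\delta H$ is big on $W$, a member of $|K_1\delta H|$ lies in a cheap divisor. Then $\cO(-R)\approx\cO(K_1\delta H-R)$ is $1$-good and we are done. This includes the case in which $W$ is a point.

So assume that $\varepsilon D-K_1\delta H$ is not big. We may work on alterations of $W$, since some alteration of $Y$ maps to each of them. Let $w=\dim W$, and divide all intersection numbers by $H^w$.

{\sl Step 1: numerical estimates.} By Reminder \ref{tools} (C), $W$ is covered by curves $C$ with $DC=O(\delta)HC$. Step 1 in the proof of Proposition \ref{curves} uses only this inequality. So it yields a line with $b(\LL)$ small, and Lemma \ref{square} applies. Its inequalities may be multiplied by nef classes. In particular $HD^{w-1}\ge(d/3)^{w-1}$.

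By Siu's inequality $D^w=O(\delta)HD^{w-1}$. Hence $RD^{w-1}\ge(d/4)^w$. As $dH-D$ is nef, we obtain
\begin{equation}\label{est}
RH^{w-1}\ge4^{-w}d,\qquad\Theta^w=o(R\Theta^{w-1}),\qquad\delta H\Theta^{w-1}=o(R\Theta^{w-1}).
\end{equation}
Put $G=R+\kappa\delta H$, with a large constant $\kappa$ depending on $r$ and $C_1$. On all surfaces, $G^2\le C_2\delta DH$ for a constant $C_2=C_2(C_1,\kappa)$, and $\Theta^2\ge2K_0\varepsilon\delta DH$. By (\ref{est}) and log-concavity we get
\begin{equation}\label{eta}
G^j\Theta^{w-j}\le\eta\,\Theta^w\qquad(2\le j\le w).
\end{equation}
Here $\eta=C_2/(2K_0\varepsilon)$ is as close to $0$ as we wish, by the choice of $K_0$.

{\sl Step 2: the case $p\ge2$.} Let two sections of $R$, or of $R'=R+c'H$, cut out a scheme $Z$ of codimension two on a resolution of $W$. To lie in $\cI_Z^j$ imposes at most $\binom{j+1}2h^0(Z,j\Theta)$ conditions on sections of $j\Theta$. By (\ref{eta}) a non-zero such section exists for large divisible $j$. So the exceptional divisor of the blow-up of $Z$ lies in a cheap divisor.

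Applying this to a general pencil in $|R|$, we get $\cO(-R)\approx\pi^*\cO(-1)$ for a morphism $\pi$ to $\PP^1$. As positive line bundles have no higher direct images, $\cO(-R)$ is $2$-good. This settles the case $p\ge2$.

Next choose $\cE'$ as in \ref{quot}, general also with respect to $W$. The ideal of maximal minors of $\cO(-c)^{e-2}\to\cE$ is generated by sections of $R'$ and has codimension $\ge2$. Principalize it, with exceptional divisor $E$. Then $E$ lies in a cheap divisor. We get a sequence of bundles
\[
0\to\cS\to\cE\to\cG\to0,
\]
in which $\cS\approx\cO(-c)^{e-2}$ and $\cG$ is a quotient of $\cE'$ of rank two with $c_1(\cG)=R'-E$. It remains to show that $\cG^*$ is $1$-good.

{\sl Step 3: a quotient of $\cG$.} Let $\xi$ be the tautological class on $\PP(\cG)$ and let $A=\frac12\kappa\delta H$. The push-forward of $\xi^{j+1}$ lies between $0$ and $R'^j$ when tested on nef classes. By (\ref{est}), Lemma \ref{square} and log-concavity,
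\[
R'^{j+1}H^{w-j-1}\le(C_3\delta)^jR'H^{w-1}
\]
with $C_3=C_3(r,C_1)$. So, for $\kappa$ large,
\[
(\xi+A)^{w+1}\ge\tbinom{w+1}2RA^{w-1}>\tfrac{w+1}3(\xi+A)^wR.
\]
Hence $\xi+A-\frac13R$ is represented by an effective $\mathbb Q$-divisor. The product of this divisor with $\xi$ pushes forward to $\frac23R+A+c'H-E$.

Each horizontal component gives an alteration of $W$ with an invertible quotient $\Lambda$ of $\cG$. The components carry natural weights with sum one. Against products of nef classes, the mean value of the nef classes $\Lambda$ is at most $\frac23R+\kappa\delta H$. By (\ref{est}) and Markov's inequality, and since $\frac89+\frac1{10}<1$, some component satisfies
\[
x:=\frac{\Lambda\Theta^{w-1}}{R\Theta^{w-1}}\le\frac34,\qquad\Lambda G^j\Theta^{w-1-j}\le10w\,G^{j+1}\Theta^{w-1-j}\quad(1\le j<w).
\]
Moreover $\Lambda^2=\Lambda c_1(\cG)-c_2(\cG)\le\Lambda G$ on nef classes. By (\ref{eta}), all products $\Lambda^iR^j\Theta^{w-i-j}$ with $i+j\ge2$ are therefore at most $10w\eta\,\Theta^w$.

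Apply Siu's inequality to $(\Lambda+\Theta)-xR$ and to $(xR+\Theta)-\Lambda$. The terms linear in $\Lambda$ and $R$ cancel, so both classes are big. They are represented by effective divisors whose sum has class $2\Theta$ and so is cheap. Thus, up to $\approx$, the bundle $\cG^*$ is an extension of line bundles of classes
\[
\Theta-xR\qquad\text{and}\qquad\Theta-(1-x)R-c'H.
\]

{\sl Step 4: conclusion.} The class $P-yR-c'H$ is nef for $y=0$ and for $y=1-2K_1\delta/d$, and hence in between. So we are done if $x\ge2K_1\delta/d$.

Otherwise take a general member $C$ of a covering family with $DC=O(\delta)HC$. As $xR+\Theta-\Lambda$ is effective, $\Lambda C=O(\delta)HC$. By Proposition \ref{curves} (ii) we get $W\subset Z_0$, a contradiction.
\end{proof}

\begin{lemma}\label{allgood}
If $W\not\subset Z_0$, then $L\mu^*\cJ$ is $1$-good.
\end{lemma}

\begin{proof}
We may assume that $\fa\cO_Y=\cO(-F)$. Choose a section $g$ of $\fa(c_0)$ which does not vanish on $W$. Bounded powers of $g$ define divisors of class $\le\delta H$. We first show that
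\begin{equation}\label{twist}
L\mu^*\cJ\approx L\mu^*(\cI\otimes^L\fa^N)\approx L\mu^*\cI\otimes\cO(-NF).
\end{equation}
The cone of $\cI\otimes^L\fa^N\to\cJ$ has the cohomology sheaves $\cJ/\cI\fa^N$ and $\mathcal{T}or_j(\cI,\cO/\fa^N)$, $j\ge1$. The first is annihilated by $\fa$. For the others we use the uniform Artin--Rees theorem \cite{Hu}: for finitely generated modules $M'\subset M$ over a Noetherian local ring there is a $q$ such that $\fa^NM\cap M'\subset\fa^{N-q}M'$ for all ideals $\fa$ and all $N\ge q$. Apply this to the Koszul syzygies of $(x_1,\dots,x_e)\subset\CC[[x_1,\dots,x_r]]$. It shows that these sheaves are annihilated by $\fa^q$, with $q$ depending only on $r$.

On the blow-up $\pi$ of $\fa$, the cones of $L\pi^*\fa^N\to\cO(-NF)$, summed over $N$, have cohomology which is finitely generated over a polynomial algebra and supported on $F$. So one power of $\fa$ annihilates them all. As $\fa$ lies in a bounded family, this power is bounded, by generic flatness and Noetherian induction. This proves (\ref{twist}).

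If $W\subset X$ we conclude by Lemma \ref{inside}, because $c_0H-F$ is nef. So let $W\not\subset X$. We may assume that $\cI\cO_Y=\cO(-\Gamma)$ and $\cJ\cO_Y$ are invertible. Then $L\mu^*\cI$ is an iterated extension of $\cO(-\Gamma)$ and the sheaves $\wedge^p\cK$, $p\geq 1$, placed in degree $1-p$.

Now $\cO(-\Gamma-NF)\approx\cJ\cO_Y$ is $1$-good by \ref{J}, and $\cO(-NF)$ is $1$-good since $P-NF$ is nef. Hence $\cO_\Gamma(-NF)$ is $1$-good. The same holds for its bounded twists by $H$, which are related to it by $\approx$. By Lemma \ref{derive} (a), all $\wedge^p\cK(-NF)$ are $1$-good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanish}]
We show by induction on $j=\dim Y\le r$:
\[
\text{if }L-P-jm\Theta\text{ is positive, then }H^i(Y,L\otimes L\mu^*\cJ)=0\text{ for }i>0.
\]
For $Y=\PP^r$ this is the theorem, with $C_0=rmK_0$.

The assertion is clear if $W$ is a point. Let $W=\LL$ be a long line and $a=a(\LL)$. Then $P-(a-N)H$ is nef, by \ref{lines}. So $R\mu_*L$ is a bundle on $\LL$ with $H^1(\mu_*L(N-a))=0$, and Proposition \ref{thick} (b) gives the assertion.

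Otherwise, after an alteration, let $\fh$ be the cheap divisor of Lemma \ref{allgood}. As $L-\fh-P$ is positive, our cohomology groups inject into those of $L|_\fh\otimes^L L\mu^*\cJ$. Write
\[
L-P-jm\Theta\sim_{\mathbb Q}K_Y+\Delta+A.
\]
After blowing up and perturbing $\Delta$, we may assume that $A$ is ample, that $\Delta+\fh$ has simple normal crossing support, and that $\lfloor\Delta+s\fh\rfloor$ jumps by one prime divisor at a time for $0<s\le1$.

The sheaves $L(-\lfloor\Delta+s\fh\rfloor)$ filter $L|_\fh$, and each factor is a line bundle $L'$ on a component $Y'$ of $\fh$. By adjunction, and as $m\Theta-s\fh$ is nef, $L'-P-(j-1)m\Theta$ is positive. If $\mu(Y')\subset X$ but $W\not\subset X$, the classes $P$ and $\Theta$ change. This only adds the nef class $(\frac12-(j-1)m\varepsilon)D$. So the induction hypothesis applies to all factors.
\end{proof}

\section{The Main Results and Two Examples}

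\begin{theorem}\label{main}
Fix $r$ and $K'>0$. Every non-scrollar $X\subset\PP^r$ with $n,e\geq 2$ and of sufficiently large degree satisfies $\reg X\le\max\{\ell(X),d-K'\sqrt d\}$.
\end{theorem}

\begin{proof}
Otherwise there is a sequence of counterexamples as in Notation \ref{seq}. Choose $K\ge C_0+K'+1$. By Theorem \ref{vanish} we have $\reg\cJ\le t+C_0\delta+r\le d-K'\sqrt d$. The sheaf $\cI/\cJ$ is a direct sum, over the long lines $\LL$, of quotients of sheaves $\cI/\cI_0\cI_\LL^j$ with $j$ small. By Proposition \ref{thick} (a) it is $\ell(X)$-regular. So $\cI$ satisfies the stated bound, a contradiction.
\end{proof}

\begin{corollary}\label{final}
Theorem \ref{A} and Corollary \ref{C} hold.
\end{corollary}

\begin{proof}
Theorem \ref{A} is clear for hypersurfaces and is proved in \cite{GLP} for curves. In the remaining cases it follows from Proposition \ref{scroll}, Theorem \ref{main} and Lemma \ref{length}. If $\reg X=d-e+1$, the same results show that either $\ell(X)=d-e+1$, or $X$ is scrollar with $f=1$ and hence a scroll.
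\end{proof}

\begin{example}
Let $X$ be a smooth divisor of bidegree $(a,f)$, with $a>f\ge1$, on the Segre variety $\PP^1\times\PP^n\subset\PP^{2n+1}$. It is scrollar of relative degree $f$, with $d=a+nf$ and $e=n+1$. A general line $\PP^1\times\{p\}$ is $a$-secant, and $a=d-f(e-1)$. So Proposition \ref{scroll} is sharp for all $f$. With $f=1$ we see that the bound of Theorem \ref{A} is attained in arbitrarily large degree.
\end{example}

\begin{example}
Let $G,G'$ be general ternary forms of degree $q-1$ and $u_0,u_1$ general forms of degree $q\ge3$. The forms $u_0,u_1,x_iG,x_iG'$ embed $\PP^2$ as a surface $X\subset\PP^7$ of degree $d=q^2$. The $(q-1)^2$ points given by $G=G'=0$ become collinear, so that $\ell(X)\ge d-2\sqrt d+1$. As $\PP^2$ does not map onto a curve, $X$ is not scrollar. So Theorem \ref{main} gives $\reg X=\ell(X)$ for large $q$. In particular, varieties with long lines need not be fibred over a curve.
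\end{example}

\begin{thebibliography}{BDPP}
\bibitem[Be]{Be} M.-A. Bertin, On the regularity of varieties having an extremal secant line, J. reine angew. Math. 545 (2002).
\bibitem[BEL]{BEL} A. Bertram, L. Ein, R. Lazarsfeld, Vanishing theorems, a theorem of Severi, and the equations defining projective varieties, J. Amer. Math. Soc. 4 (1991).
\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun, T. Peternell, The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension, J. Algebraic Geom. 22 (2013).
\bibitem[BS]{BS} M. Brodmann, P. Schenzel, Projective curves with maximal regularity and applications to syzygies and surfaces, arXiv:0905.4574.
\bibitem[C]{C} M. Chardin, Une majoration de la fonction de Hilbert et ses cons\'equences pour l'interpolation alg\'ebrique, Bull. Soc. Math. France 117 (1989).
\bibitem[EG]{EG} D. Eisenbud, S. Goto, Linear free resolutions and minimal multiplicity, J. Algebra 88 (1984).
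\bibitem[F]{F} W. Fulton, Intersection Theory, 2nd ed., Springer, 1998.
\bibitem[GLP]{GLP} L. Gruson, R. Lazarsfeld, C. Peskine, On a theorem of Castelnuovo, and the equations defining space curves, Invent. Math. 72 (1983).
\bibitem[HK]{HK} J. I. Han, S. Kwak, Surface counterexamples to the Eisenbud--Goto conjecture, Trans. Amer. Math. Soc. 377 (2024).
\bibitem[Hu]{Hu} C. Huneke, Uniform bounds in Noetherian rings, Invent. Math. 107 (1992).
\bibitem[I]{I} B. Ilic, Geometric properties of the double-point divisor, Trans. Amer. Math. Soc. 350 (1998); numbering as in arXiv:alg-geom/9503009.
\bibitem[K]{K} S. Kwak, Castelnuovo regularity for smooth subvarieties of dimensions 3 and 4, J. Algebraic Geom. 7 (1998).
\bibitem[KP]{KP} S. Kwak, J. Park, A bound for Castelnuovo--Mumford regularity by double point divisors, arXiv:1406.7404.
\bibitem[L1]{L1} R. Lazarsfeld, A sharp Castelnuovo bound for smooth surfaces, Duke Math. J. 55 (1987).
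\bibitem[L2]{L2} R. Lazarsfeld, Positivity in Algebraic Geometry I, II, Springer, 2004.
\bibitem[MP]{MP} J. McCullough, I. Peeva, Counterexamples to the Eisenbud--Goto regularity conjecture, J. Amer. Math. Soc. 31 (2018).
\bibitem[NP]{NP} W. Niu, J. Park, A Castelnuovo--Mumford regularity bound for scrolls, arXiv:1603.02382.
\bibitem[P]{P} H. Pinkham, A Castelnuovo bound for smooth surfaces, Invent. Math. 83 (1986).
\bibitem[R]{R} I. Reider, Vector bundles of rank 2 and linear systems on algebraic surfaces, Ann. of Math. 127 (1988).
\end{thebibliography}
\end{document}
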